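\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\o}{{\mathcal O}}
\newcommand{\p}{{\mathbb P}}
\newcommand{\f}{{\mathbb F}}
\newcommand{\q}{{\mathbb Q}}
\newcommand{\ia}{{\mathfrak a}}
\newcommand{\prob}{\operatorname{Prob}}
\newcommand{\ex}{\operatorname{E}}

\begin{document}

\title[Random Fano hypersurfaces]
{Rational curves on random Fano hypersurfaces over finite and local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

This paper constructs rational curves through given points on hypersurfaces
of degree $d\leq n$ in $\p^n$, over finite fields of any size. The curves are
then lifted to local fields, with no assumption of good reduction.

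Koll\'ar and Szab\'o \cite[Thm.~2]{KS} proved that a finite smooth subscheme
$S$ of a smooth, projective, separably rationally connected variety $X$ of
dimension $\geq 3$ over $\f_q$ lies on a smooth rational curve, once $q$ is
large in terms of $\deg X$, $\dim X$ and $\deg S$. They deduced that
R-equivalence is trivial on such varieties, and on their lifts to local
fields \cite[Thms.~7, 8]{KS}. Their Questions 11 and 12 ask whether $q$ has to
be large at all. The hypothesis comes from the Lang--Weil estimate, which
says nothing about a complicated moduli space over a field like $\f_2$.

We remove the hypothesis on $q$ for all but an exponentially small proportion
of hypersurfaces. The results reach $d=n$, the end of the Fano range.

\begin{defn}
Let $V=V(n,d)$ be the space of forms of degree $d$ in $x_0,\dots,x_n$ over
$k=\f_q$. For $F\in V$ let $X_F\subset\p^n$ be its zero scheme and
$X_F^{sm}$ the open subset where some partial derivative of $F$ is nonzero.
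A property holds {\it outside a proportion} $\epsilon$ of a finite set if it
fails for at most that fraction of the elements.
\end{defn}

\begin{thm}\label{interp.thm}
Let $k=\f_q$ be any finite field and assume that $6400\,m^3\leq d\leq n$.
The following holds for $F$ outside a proportion $q^{-2mn}$ of $V$.

For every subscheme $T\subset\p^1_k$ with $1\leq\deg T\leq m$, every embedding
$T\to X_F^{sm}$ extends to an embedding $f:\p^1_k\to X_F^{sm}$ such that
$f^*T_{X_F}(-T)$ is ample.
\end{thm}

\begin{rem}
(1) Thus a subscheme $S\subset X_F^{sm}$ of degree between $1$ and $m$ lies on
a smooth rational curve over $k$ if and only if it is isomorphic to a
subscheme of $\p^1_k$. For these $F$ and $S$, the obvious necessary condition
noted in \cite[Rem.~3]{KS} is the only one. It also follows that, for any
smooth curve $C$, a morphism from a finite subscheme of $C$ to such an $S$
extends to $C\to X_F$.

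(2) The curves have degree of order $nm^2$. We have not tried to optimize
the constants.
\end{rem}

The applications concern the following notion, due to Manin.

\begin{defn}
Let $X$ be a proper scheme over a field $K$. {\it R-equivalence} is the
smallest equivalence relation on $X(K)$ which identifies $f(0)$ and $f(\infty)$
for every $K$-morphism $f:\p^1\to X$. It is {\it trivial} if there is at most
one class.
\end{defn}

In (\ref{good.defn}) we single out certain forms in $V$ and call them
{\it good}. A good form may define a singular hypersurface.

\begin{thm}\label{finite.thm}
Let $k=\f_q$ be any finite field and assume that $10^5\leq d\leq n$. Forms are
good outside a proportion $q^{-n\sqrt d/50}$ of $V$. If $F$ is good, then any
two points of $X_F(k)$, singular or not, lie on a smooth rational curve in
$X_F$ defined over $k$. In particular, R-equivalence is trivial on $X_F(k)$.
\end{thm}

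\begin{thm}\label{local.thm}
Let $\o_K$ be a complete discrete valuation ring with quotient field $K$ and
residue field $\f_q$, and assume that $10^5\leq d\leq n$. Let $X\subset\p^n_K$
be a smooth hypersurface, given by a form of degree $d$ over $\o_K$ whose
reduction is a good form. Then R-equivalence is trivial on $X(K)$.

Hence R-equivalence is trivial for all forms over $\o_K$ outside a set of Haar
measure at most $q^{-n\sqrt d/50}$.
\end{thm}

By \cite[Cor.~9]{KS}, R-equivalence on a rationally connected variety over
$\q$ is trivial over $\q_p$ for all but finitely many $p$. For most Fano
hypersurfaces of large degree there is no exceptional prime.

\begin{cor}\label{global.cor}
Assume that $10^5\leq d\leq n$ and order the forms of degree $d$ in
${\mathbb Z}[x_0,\dots,x_n]$ by the largest absolute value of a coefficient.
Outside a set of upper density at most $2^{1-n\sqrt d/50}$, the hypersurface
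$X$ is smooth and R-equivalence is trivial on $X(\q_p)$ for every prime $p$.
\end{cor}

\begin{rem}
Over a finite field, small degrees are covered by a classical argument.
For $x,y\in X_F(k)$, the identities $F(x+tz)=F(y+tz)=0$ in $t$ amount to
homogeneous equations for $z$ whose degrees add up to $d^2$. If $d^2\leq n$,
the Chevalley--Warning theorem therefore joins $x$ to $y$ by at most two
lines. Combining this with (\ref{finite.thm}), we see that for $n\geq 10^{10}$,
for every $d\leq n$ and every $q$, R-equivalence is trivial on $X_F(k)$ outside
a proportion $q^{-6n}$ of $V$.
\end{rem}

\begin{say}[Earlier work]
Results over small fields have relied on special geometry or on low degree.
Cubics are treated in \cite{SD} and \cite{Ko08}. The circle method counts
rational curves over a fixed $\f_q$ when $n$ is exponentially large in $d$
\cite{BV}. For smooth, separably rationally connected reduction, \cite{Ko04}
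identifies R-equivalence over $K$ with R-equivalence over the residue field.
For arbitrary reduction the number of classes is finite \cite{Ko99}. Very free
curves on general Fano hypersurfaces over $\bar k$ are constructed in
\cite{CZ}. Recently Tian and Xu \cite{TX} proved the integral Tate conjecture
for one-cycles on separably rationally connected varieties, with applications
over finite fields. That work concerns cycles, and does not give rational
curves over the ground field.

Our method combines familiar ideas. Averaging over the coefficients of a Fano
hypersurface is the approach of Browning, Le Boudec and Sawin \cite{BLS} to
the Hasse principle. They estimate a variance. Conditioning on finitely many
Taylor coefficients is as in Poonen's sieve \cite{Po}. High moments of the
number of zeros of a random polynomial are used by Bukh \cite{Bu}. The use of
regularity to count the hypersurfaces containing a curve goes back at least to
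\cite{Ka}. The additional point here is to make many curves through the
{\it same} points, together with their normal bundles, independent of each
other.
\end{say}

\begin{say}[Open problems]
These results fall short of settling Questions 11 and 12 of \cite{KS}, which
are about every separably rationally connected variety. We do not know if the
exceptional sets contain any smooth hypersurface on which R-equivalence is
nontrivial.

Over a finite field our proportions are taken among all forms. We do not
estimate how many of them are smooth; the density theorem of \cite{Po} needs
$d$ large compared with $n$. This issue does not arise in (\ref{local.thm})
and (\ref{global.cor}), where almost every hypersurface is smooth.

Finally, there are only finitely many forms to average over, so the method
cannot treat subschemes $T$ of unbounded degree.
\end{say}

\begin{say}[Notation]\label{notation.say}
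All the results follow from one statement about forms with prescribed Taylor
expansion along a finite scheme. Fix $m\geq 1$ and an even number $R\geq 20$
such that
$$
16mR^2\leq d\leq n,
$$
and set
$$
s=2R-1,\quad M=sm,\quad a=2M,\quad e=n(M+1),\quad e'=e-M.
$$
We repeatedly use the resulting inequalities
$$
n\geq 6400,\quad RM\leq n/8,\quad 4aR\leq d,\quad e\leq n^2/150.
$$
Write $H_j=H^0(\p^1_k,\o(j))$. Let $T\subset\p^1$ be an effective divisor of
degree $m$ and $\iota:T\to\p^n$ an embedding with image $S$. Set $D=sT$ and let
$\Pi\in H_M$ be an equation of $D$. Put
$$
U=H^0(\p^n,I_S^s(d))\subset V,
$$
and let $\xi\subset V$ be a coset of $U$ whose members vanish on $S$. The
partial derivatives of a form in $U$ are sections of $I_S^{s-1}(d-1)$. Let
$T_0$ be the reduced divisor of those points of $T$ where all the partial
derivatives $\partial_iF$ vanish. It is the same for every $F\in\xi$.
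\end{say}

\begin{defn}\label{adm.defn}
A set $\Gamma$ of embeddings $\gamma:D\to\p^n$ extending $\iota$ is
{\it admissible} for $\xi$ if the following hold for one, hence for every,
$F\in\xi$.
\begin{enumerate}
\item $\gamma^*F=0$ for every $\gamma\in\Gamma$.
\item For every $\gamma\in\Gamma$ and every point of $T_0$, one of the
$\gamma^*\partial_iF$ vanishes there to order exactly $1$.
\item $\gamma(D)\cap\gamma'(D)=S$, as schemes, whenever $\gamma\neq\gamma'$.
\item $|\Gamma|\geq q^{3n/4}$.
\end{enumerate}
\end{defn}

\begin{thm}\label{main.thm}
Let $\Gamma$ be admissible for $\xi$. For $F$ outside a proportion
$q^{-nR/5}$ of $\xi$ there is an $f\in H_e^{n+1}$, without common zeros, such
that
\begin{enumerate}
\item $f$ defines an embedding $\p^1\to X_F$ whose restriction to $D$ is in
$\Gamma$, and
\item the following linear map is surjective:
$$
H_{e'}^{n+1}\to H^0\bigl(\p^1,\o(de-M)(-T_0)\bigr),\qquad
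u\mapsto\sum_i u_i\,(\partial_iF)(f).
$$
\end{enumerate}
\end{thm}

\begin{say}[Main steps of the proof of (\ref{main.thm})]
Choose $F\in\xi$ uniformly at random. We estimate the $R$-th central moment of
a weighted count of the curves $f$. A variance would not be enough. Two random
curves meet with probability about $q^{-n}$, while in the applications we have
to handle at least $q^{2n}$ choices of $S$ at once.
\begin{enumerate}
\item In (\ref{regular.lem}) we show that at least half of the candidate
curves are $a$-regular. This controls the restriction of forms to a curve and
to its first order neighborhood (\ref{restr.lem}).
\item In (\ref{free.lem}) we show that, given that $X_F$ contains such a
curve, (\ref{main.thm}.2) holds with probability at least $1/2$.
\item In (\ref{indep.lem}) we prove that a curve which meets $R-1$ others only
in $S$ is independent of them. This is where we need to have fixed $F$ modulo
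$I_S^s$. Further intersections are rare enough to outweigh the correlation
they cause (\ref{meet.lem}).
\item The moment is computed in (\ref{moment.say}).
\end{enumerate}
\end{say}

We start with two classical facts about binary forms.

\begin{lem}\label{binary.lem}
{\rm (1)} Let $L,L'$ be line bundles on $\p^1$ with $\deg L'\geq\deg L-1$. If
$W\subset H^0(L)$ generates $L$, then $W\otimes H^0(L')\to H^0(L\otimes L')$ is
surjective.

{\rm (2)} For every nonzero $\lambda\in H_N^*$ there is an integer
$1\leq r(\lambda)\leq N/2+1$ such that, whenever $i+j=N$ and $i,j\geq 0$, the
pairing $(u,v)\mapsto\lambda(uv)$ on $H_i\times H_j$ has rank
$\min(i+1,j+1,r(\lambda))$. At most $2q^{2r}$ functionals have $r(\lambda)=r$.
\end{lem}

\begin{proof}
The kernel of $W\otimes\o\to L$ is a sum of line bundles $\o(-c_i)$ with
$c_i\geq 0$ and $\sum c_i=\deg L$. Its twist by $L'$ has no $H^1$, which gives
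(1).

The kernels of the pairings in (2) are the graded pieces of an ideal. By a
theorem of Sylvester and Macaulay, valid in every characteristic, it is a
complete intersection of forms of degrees $r$ and $N+2-r\geq r$; see
\cite[Sec.~1.3]{IK}. This gives the ranks. There are fewer than $2q^r$ choices
for a generator $g$ of degree $r$ up to scalars, and $q^r$ functionals vanish
on $gH_{N-r}$.
\end{proof}

\begin{say}[Step 1]
For each $\gamma\in\Gamma$ fix $\sigma_\gamma\in H^0(D,\o(e))^{n+1}$
representing $\gamma$, and set
$$
{\mathcal A}_\gamma=\{f\in H_e^{n+1}: f|_D=\sigma_\gamma\}.
$$
This is a coset of $\Pi H_{e'}^{n+1}$. Call $f\in{\mathcal A}_\gamma$
{\it regular} if it has no common zeros and defines an embedding whose image
$C$ has $a$-regular ideal sheaf $I_C$. We then identify $C$ with $\p^1$, so
that $\o_C(1)$ has degree $e$, and we write $N_C$ for the normal bundle of $C$
in $\p^n$.
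\end{say}

\begin{lem}\label{regular.lem}
At least half of the elements of ${\mathcal A}_\gamma$ are regular.
\end{lem}

\begin{proof}
Put $\nu=\lfloor n/3\rfloor$. The coordinates of $\sigma_\gamma$ lie in a space
of dimension $M$. After a linear change of coordinates, $2\nu$ of them are
zero. The corresponding coordinates of a random $f\in{\mathcal A}_\gamma$ are
$\Pi h_1,\dots,\Pi h_\nu,\Pi h'_1,\dots,\Pi h'_\nu$, where the $h_i,h'_j$ are
independent and uniformly distributed in $H_{e'}$.

If the products $h_ih'_j$ do not span $H_{2e'}$, they are all killed by some
$\lambda\neq 0$. Fix $\lambda$ and let $r=r(\lambda)$, the rank of the
associated bilinear form on $H_{e'}$. A space of dimension $r$ has at most
$4q^{j(r-j)}$ subspaces of dimension $j$. Thus the $h_i$ span a space of
dimension $j$ modulo the radical with probability at most
$4q^{-(\nu-j)(r-j)}$. In that case all the $h'$ are orthogonal to them with
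probability $q^{-j\nu}$. For $0\leq j\leq\min(\nu,r)$ we have
$$
(\nu-j)(r-j)+j\nu=\nu r-jr+j^2\geq\nu\min(r/2,\nu).
$$
So the products fail to span with probability at most
$$
\sum_{r=1}^{e'+1}8(\nu+1)\,q^{2r-\nu\min(r/2,\nu)}\leq n^3q^{-n/7}<1/2.
$$

Assume now that they span, and let $W\subset H_e$ be the span of the
coordinates of $f$. The $h_i$ have no common zero and neither has
$\sigma_\gamma$, hence $W$ generates $\o(e)$. Since
$W^2\supset\Pi^2H_{2e'}$, repeated use of (\ref{binary.lem}.1) gives
$W^{a-1}\supset\Pi^2H_{(a-1)e-2M}$. The restriction of $f$ to $2D$ is an
embedding, because its restriction to $D\supset 2T$ is. A subscheme of length
$2M=a$ imposes independent conditions on forms of degree $a-1$. Therefore
$W^{a-1}=H_{(a-1)e}$.

This shows that $f$ is an embedding and that $H^1(I_C(a-1))=0$. Also
$H^2(I_C(a-2))=H^1(\o_C(a-2))=0$, and $H^i(I_C(a-i))=0$ for $i\geq 3$.
\end{proof}

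\begin{lem}\label{restr.lem}
Let $C$ be the image of a regular $f$ and put $b=a(2R-1)$. Let $\ia$ be an
ideal sheaf on $\p^n$ such that $\ia(b)$ is globally generated and
$\ia\o_C=\o_C(-E)$ for a divisor $E$. Then the natural maps
$$
H^0(\ia(d))\to H^0\bigl(\o_C(d)(-E)\bigr),\qquad
H^0(\ia I_C(d))\to H^0\bigl(N_C^*(d)(-E)\bigr)
$$
are surjective.
\end{lem}

\begin{proof}
Let $c\geq 2b$. The sections of $\ia(b)$ generate $\o_C(b)(-E)$, and every
section of $\o_C(c-b)$ is the restriction of a form. By (\ref{binary.lem}.1),
$H^0(\ia(c))$ maps onto $H^0(\o_C(c)(-E))$. Since $d-a\geq 2b$, this applies to
$c=d$ and to $c=d-a$.

An $a$-regular sheaf has a presentation
$$
\o(-a-1)^{\oplus}\to H^0(I_C(a))\otimes\o(-a)\to I_C\to 0;
$$
see \cite[Sec.~1.8]{La}. Tensor it with $\o_C(d)(-E)$. The line bundle
$\o_C(d-a-1)(-E)$ has nonnegative degree, so the image of the first term has no
$H^1$. Hence $H^0(I_C(a))\otimes H^0(\o_C(d-a)(-E))$ maps onto
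$H^0(N_C^*(d)(-E))$. The case $c=d-a$ now gives the second claim.
\end{proof}

We apply this to products of powers of $I_S$ and of ideals of regular curves.
The sheaves $I_S(m)$ and $I_C(a)$ are globally generated, and in each
application the degrees add up to at most $b$.

\begin{say}[Step 2]
For regular $f$, let $A_f$ be the event that $F(f)=0$. Let $B_f\subset A_f$ be
the event that, in addition, (\ref{main.thm}.2) holds. Set
$$
\rho=q^{-(de+1-M)}.
$$
\end{say}

\begin{lem}\label{free.lem}
$\prob(A_f)=\rho$ and $\prob(B_f)\geq\rho/2$.
\end{lem}

\begin{proof}
By (\ref{adm.defn}.1), $F(f)$ lies in $H^0(\o_C(d)(-D))$, which has dimension
$de+1-M$. Applying (\ref{restr.lem}) to $I_S^s$, we see that $U$ maps onto this
space. This proves the first claim.

Now condition on $A_f$. Then $F$ is uniformly distributed in a coset of
$U\cap H^0(I_C(d))$. Applying (\ref{restr.lem}) to $I_S^{s-1}$, we see that the
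differentials along $C$ of the forms in this subspace include all of
$$
\Omega:=H^0\bigl(N_C^*(d)(-(s-1)T)\bigr).
$$

Suppose that a nonzero functional $\lambda$ kills the image of the map
(\ref{main.thm}.2). Let $G$ be the subspace of the target consisting of the
forms which vanish on $(s-1)T$. It has codimension at most $M$, and
$G\cong H_{de-M-(s-1)m}$. By (\ref{adm.defn}.2), the $(\partial_iF)(f)$
generate the ideal of $T_0$ near $T$. So the image maps onto the quotient by
$G$, and therefore $\lambda|_G\neq 0$. Let $r=r(\lambda|_G)$. Then
$1\leq r\leq de/2$, and each value of $r$ occurs for at most $2q^{2r+M}$
functionals $\lambda$.

A fixed $\lambda$ kills the image with probability at most $q^{-\kappa}$, where
$\kappa$ is the rank of the pairing that $\lambda$ induces on
$\Omega\times H_{e'}^{n+1}$. This pairing factors through the map
$H_{e'}^{n+1}\to H^0(N_C(-D))$ given by $u\mapsto\Pi u$. By the Euler sequence
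and the normal bundle sequence, the cokernel of this map has dimension at most
$h^1(\o(-M))+h^1(\o(2-M))\leq 2M$.

Write $N_C=\bigoplus_{i=1}^{n-1}\o(a_i)$. Then $\sum a_i=(n+1)e-2$. Moreover
$e\leq a_i\leq ae$, since $N_C(-1)$ and $N_C^*(a)$ are globally generated.
Applying (\ref{binary.lem}.2) to each summand, we get
$$
\kappa\geq\sum_i\min(a_i-M+1,r)-2M.
$$
The function $\phi(r)=\sum_i\min(a_i-M+1,r)-2r$ is concave. We have
$\phi(1)=n-3$ and, because $d\leq n$,
$$
\phi(de/2)=(n+1-d)e-2-(n-1)(M-1)\geq 2n+M-3.
$$
Hence $\kappa\geq 2r+n-3-2M$ for all $r$ that occur. Summing over $\lambda$,
the conditional probability that (\ref{main.thm}.2) fails is at most
$de\,q^{3M+3-n}<1/2$.
\end{proof}

\begin{say}[Step 3]
For regular $f,f'$ with images $C,C'$ set
$$
\delta(f,f')=\deg(C\cap C')-m\geq 0,
$$
with $\delta=\infty$ if $C=C'$. Thus $\delta=0$ means that $C\cap C'=S$ as
schemes.
\end{say}

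\begin{lem}\label{indep.lem}
Let $f,f_1,\dots,f_l$ be regular, where $l\leq R-1$.
\begin{enumerate}
\item If $l=R-1$ and $\delta(f,f_j)=0$ for all $j$, then $B_f$ is independent
of the collection $B_{f_1},\dots,B_{f_l}$.
\item In general, with $\delta=\sum_j\delta(f,f_j)$,
$$
\prob\Bigl(A_f\cap\bigcap_jA_{f_j}\Bigr)\leq
\rho\cdot\min(\rho^{-1},q^{\delta})\cdot\prob\Bigl(\bigcap_jA_{f_j}\Bigr).
$$
\end{enumerate}
\end{lem}

\begin{proof}
Let $C,C_j$ be the images. The event $B_f$ depends only on $F$ modulo $I_C^2$.
Let $U'\subset U$ be the subspace of forms lying in every $I_{C_j}^2$. For (1)
it is enough to show that every $G\in U$ is congruent to an element of $U'$
modulo $I_C^2$.

Take $\ia=\prod_jI_{C_j}^2$. Then $\ia\subset I_S^{s-1}$ and
$\ia\o_C=\o_C(-(s-1)T)$. Both $H^0(\ia I_S(d))$ and $H^0(\ia I_C(d))$ are
contained in $U'$. By (\ref{restr.lem}) for $\ia I_S$, after subtracting an
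element of the first space we may assume that $G$ vanishes on $C$. Since
$G\in U$, its differential along $C$ vanishes on $(s-1)T$. By
(\ref{restr.lem}) for $\ia$, after subtracting an element of the second space
$G$ lies in $I_C^2$. This proves (1).

The bound with $\rho^{-1}$ in (2) is trivial, so assume that $\delta<\infty$.
Take $\ia=I_S^{s-l}\prod_jI_{C_j}$. Adding a section of $\ia(d)$ to $F$
preserves $\xi$ and the events $A_{f_j}$. The ideal $\ia\o_C$ defines a divisor
of degree $M+\delta$. By (\ref{restr.lem}), the restrictions of these sections
to $C$ form a space of dimension at least $de+1-M-\delta$. This gives (2).
\end{proof}

A {\it random regular curve} is obtained by choosing $\gamma\in\Gamma$
uniformly, and then choosing a regular $f\in{\mathcal A}_\gamma$ uniformly. Put
$$
v(f,f')=
\begin{cases}
0&\text{if }\delta(f,f')=0,\\
q^{R\delta(f,f')}&\text{if }0<\delta(f,f')<\infty,\\
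\rho^{-1}&\text{if }\delta(f,f')=\infty.
\end{cases}
$$

\begin{lem}\label{meet.lem}
Fix a regular $f'\in{\mathcal A}_{\gamma'}$ and let $f$ be a random regular
curve. Then $\ex v(f,f')\leq q^{-3n/5}$.
\end{lem}

\begin{proof}
Fewer than $q^4$ elements of $H_e^{n+1}$ parametrize $C'$ isomorphically. By
(\ref{regular.lem}), the case $C=C'$ contributes at most
$$
2q^{4-(n+1)(e'+1)}\rho^{-1}=2q^{4-(n+1-d)e+nM-n}\leq 2q^{4-2n}.
$$

Next fix $\gamma$ and assume that $C\neq C'$. Put $D_0=D$ if $\gamma=\gamma'$,
and $D_0=T$ otherwise. Then $f^{-1}(C')=D_0+E$ for an effective divisor $E$.
Its degree $j$ is at most $ae$, since $I_{C'}(a)$ is globally generated. If
$\gamma\neq\gamma'$, then $E$ is disjoint from $T$ by (\ref{adm.defn}.3).

There are fewer than $2q^j$ effective divisors $E$ of degree $j$. Fix one, and
write $f=f^0+\Pi h$ with $f^0\in{\mathcal A}_\gamma$ fixed and
$h\in H_{e'}^{n+1}$. The punctured affine cone $\hat C'$ over $C'$ is a smooth
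surface with $Q^2-1$ points over $\f_Q$. If $\gamma\neq\gamma'$, then $f|_E$ is
one of its at most $q^{2j}$ points with values in $\o_E$. If $\gamma=\gamma'$,
then $f|_{D+E}$ is one of its at most $q^{2j}$ points with values in
$\o_{D+E}$ which extend $\sigma_\gamma$. In both cases there are at most
$q^{2j}$ possibilities for $h|_E$. For uniformly distributed $h$, each has
probability at most $q^{-(n+1)\min(j,e'+1)}$. Using (\ref{regular.lem}) again,
$$
\prob(\deg E=j\mid\gamma)\leq 4q^{3j-(n+1)\min(j,e'+1)}.
$$
Since $(R+3)a\leq 0.3\,n$ and $e'\geq 0.99\,e$, we get
$$
\eta:=\sum_{j=1}^{ae}4q^{(R+3)j-(n+1)\min(j,e'+1)}
\leq 4ae\,q^{-0.9n}\leq q^{-0.8n}.
$$

If $\gamma\neq\gamma'$, then $\delta=j$ and the contribution is at most $\eta$.
If $\gamma=\gamma'$, then $\delta\leq j+M$ and the contribution is at most
$$
|\Gamma|^{-1}q^{RM}(1+\eta)\leq 2q^{-5n/8}.
$$
The three contributions add up to less than $q^{-3n/5}$.
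\end{proof}

\begin{say}[Step 4 of the proof of (\ref{main.thm})]\label{moment.say}
For regular $f$ set $Y_f={\mathbf 1}_{B_f}/\prob(B_f)-1$. This is a function of
$F$ with mean zero. Let $Y=\ex_fY_f$ be its average over a random regular
curve. If the conclusion of (\ref{main.thm}) fails for $F$, then $Y(F)=-1$.
Since $R$ is even, the proportion of such $F$ is at most
$$
\ex_FY^R=\ex_{f_1,\dots,f_R}\ \ex_F\prod_{i=1}^RY_{f_i},
$$
where the $f_i$ are independent random regular curves.

Form a graph on $\{1,\dots,R\}$ by joining $i\neq j$ if $\delta(f_i,f_j)>0$. If
it has an isolated vertex, the inner expectation is zero by
(\ref{indep.lem}.1). Otherwise there is a set $J$ of at most $R/2$ vertices
such that every other vertex has a neighbor in $J$. To see this, color a
spanning forest with two colors and take the smaller color class.

Fix such a set $J$ and renumber so that its elements come first. Put
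$$
w_i=\min\bigl(\rho^{-1},q^{\sum_{j<i}\delta(f_i,f_j)}\bigr)\geq 1,\qquad
v_i=\sum_{j<i}v(f_i,f_j).
$$
By (\ref{free.lem}), $|Y_f|\leq 1+2\rho^{-1}{\mathbf 1}_{A_f}$. Expanding the
product and applying (\ref{indep.lem}.2) to each term, we get
$$
\ex_F\prod_i|Y_{f_i}|\leq 3^R\prod_iw_i.
$$
We always have $w_i\leq 1+v_i$. If $i$ has an earlier neighbor, then
$w_i\leq v_i$. So the tuples for which $J$ has the above property contribute at
most
$$
3^R\,\ex_{f_1,\dots,f_R}\ \prod_{i\in J}(1+v_i)\prod_{i\notin J}v_i.
$$
By (\ref{meet.lem}), the expectation of $v_i$ given $f_1,\dots,f_{i-1}$ is at
most $Rq^{-3n/5}\leq q^{-n/2}$. Averaging over $f_R,f_{R-1},\dots,f_1$ in turn,
we bound the contribution by $3^R(2q^{-n/2})^{R/2}$. There are at most $2^R$
sets $J$, hence
$$
\ex_FY^R\leq(72\,q^{-n/2})^{R/2}\leq q^{-nR/5}.
$$
This proves (\ref{main.thm}).\qed
\end{say}

\begin{say}[Proof of (\ref{interp.thm})]\label{interp.pf}
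Take $R=20m$. Fix a divisor $T$ of degree $m'\leq m$ and an embedding
$\iota:T\to\p^n$. Since $16m'R^2\leq d$, we can use (\ref{notation.say}) with
$m'$ in place of $m$. Let $\xi$ be a coset whose members $F$ satisfy
$S\subset X_F^{sm}$. Then $T_0=\emptyset$.

We construct an admissible set. Fix $F\in\xi$, and let $x$ be a point of
multiplicity $j$ in $T$. Near $x$, the map $\iota$ is a point of $X_F^{sm}$
with values in $k(x)[t]/(t^j)$. Its extensions to $k(x)[t]/(t^{j+1})$ form a
torsor under the tangent space of $X_F$, which has dimension $n-1$. If $j=1$,
choose $q^{n-2}$ tangent vectors spanning distinct lines. If $j\geq 2$, choose
$q^{n-2}$ extensions which are distinct modulo the tangent line of $\iota$. In
both cases we get $q^{n-2}$ embeddings with distinct images. By smoothness,
each extends to $k(x)[t]/(t^{sj})$. Number these extensions at every point of
$T$, and let $\gamma_i:D\to X_F$ be given by the $i$-th one at each point. The
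$\gamma_i$ form an admissible set.

By (\ref{main.thm}), outside a proportion $q^{-4mn}$ of $\xi$ there is an
embedding $f$ which extends $\iota$ and satisfies (\ref{main.thm}.2). As
$T_0=\emptyset$, the $(\partial_iF)(f)$ have no common zero, so the curve lies
in $X_F^{sm}$. Let ${\mathcal K}$ be the kernel of the map
$\o(e)^{n+1}\to\o(de)$ that they define. Then (\ref{main.thm}.2) gives
$H^1({\mathcal K}(-M))=0$. The bundle $f^*T_{X_F}$ is a quotient of
${\mathcal K}$, so all its summands have degree at least $M-1>m'$.

The number of pairs $(T,\iota)$ is at most
$\sum_{m'\leq m}2q^{m'}q^{(n+1)m'}\leq q^{2mn}$. Summing over them proves the
theorem.\qed
\end{say}

For the rest of the paper assume that $10^5\leq d\leq n$, and let $R$ be the
largest even number with $32R^2\leq d$. We use (\ref{notation.say}) for $m=1$,
$T=\{0\}$ and for $m=2$, $T=\{0,\infty\}$.

At a singular point $x\in X_F(k)$, the affine equation of $X_F$ is
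$Q(y)+F_3(y)+\cdots$ with $Q$ quadratic. Let
$\beta_x(v,w)=Q(v+w)-Q(v)-Q(w)$ be the associated bilinear form on $T_x\p^n$.

\begin{defn}\label{good.defn}
A form $F\in V$ is {\it good} if the following hold.
\begin{enumerate}
\item $\beta_x$ has rank at least $5$ at every singular point $x\in X_F(k)$.
\item Let $m\in\{1,2\}$, let $\iota:T\to X_F$ be an embedding, and let
$\Lambda_x\subset T_x\p^n$ be a hyperplane defined over $k$ for each point $x$
of its image. Then $\iota$ extends to an embedding $\p^1\to X_F$, given by some
$f\in H_e^{n+1}$ without common zeros which satisfies (\ref{main.thm}.2).
Moreover, at each singular $x\in\iota(T)$, the tangent vector $v$ of $f$
satisfies $v\in\Lambda_x$ and $\beta_x(v,\Lambda_x)\neq 0$.
\end{enumerate}
\end{defn}

\begin{say}[Proof of (\ref{finite.thm})]
The claim about rational curves is contained in (\ref{good.defn}.2). It remains
to count the forms which are not good.

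Given that $X_F$ is singular at $x$, the form $\beta_x$ is uniformly
distributed among all symmetric forms, or among all alternating forms if $q$ is
even. There are at least $q^{n(n-1)/2}$ of these, and at most $q^{4n}$ have
rank $\leq 4$. Summing over $x\in\p^n(k)$, we see that (\ref{good.defn}.1)
holds outside a proportion $q^{-n^2/3}$.

Now fix $\iota:T\to\p^n$ and the hyperplanes $\Lambda_x$. Let $\xi$ be a coset
such that $\beta_x$ has rank at least $5$ at the singular points of $S$, and
fix $F\in\xi$. At a smooth point of $S$ we choose jets as in (\ref{interp.pf}).

At a singular point $x$, the restriction of $\beta_x$ to $\Lambda_x$ has rank
at least $3$, so its radical has at most $q^{n-4}$ elements. By Warning's
theorem \cite{Wa}, a quadratic form in $n-1$ variables has at least $q^{n-3}$
zeros. Hence at least $q^{n-4}$ lines are spanned by vectors $v\in\Lambda_x$
with $Q(v)=0$ and $\beta_x(v,\Lambda_x)\neq 0$. For such a $v$, Hensel's lemma
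gives a solution $w\in k[[t]]^n$ of
$$
Q(w)+tF_3(w)+\cdots=0,\qquad w(0)=v.
$$
The arc $y=tw$ lies on $X_F$. Along it, the gradient of the equation is
$t\beta_x(v,\cdot)$ modulo $t^2$, so (\ref{adm.defn}.2) holds. Truncating these
arcs, we obtain an admissible set with $q^{n-4}$ elements.

By (\ref{main.thm}), the required curve exists outside a proportion $q^{-nR/5}$
of $\xi$. There are at most $q^{4n+3}$ choices of $m$, $\iota$ and the
$\Lambda_x$. Since $R\geq\sqrt{d/32}-2$ and $d\geq 10^5$, the proportion of
forms which are not good is at most
$$
q^{-n^2/3}+q^{4n+3-nR/5}\leq q^{-n\sqrt d/50}.
$$
This proves (\ref{finite.thm}).\qed
\end{say}

\begin{say}[Proof of (\ref{local.thm})]
Let ${\mathbf F}$ be the equation of $X$ over $\o_K$ and $F$ its reduction.
Represent two points of $X(K)$ by primitive vectors
${\mathbf x},{\mathbf y}\in\o_K^{n+1}$. Assume first that their reductions
$x,y\in X_F(k)$ are distinct.

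Since $X$ is smooth, $\nabla{\mathbf F}({\mathbf x})\neq 0$. Its kernel
$L_x\subset\o_K^{n+1}$ is a direct summand of corank $1$ which contains
${\mathbf x}$. The reduction $\bar L_x$ defines a hyperplane
$\Lambda_x\subset T_x\p^n$. Define $L_y$ and $\Lambda_y$ in the same way. Let
$f=\sum_{j=0}^ef_jt^j$, with $f_j\in k^{n+1}$, be given by (\ref{good.defn}.2).
After rescaling, ${\mathbf x}$ and ${\mathbf y}$ reduce to $f_0$ and $f_e$.

Let ${\mathbf A}$ be the affine space over $\o_K$ of all
${\mathbf f}=\sum_{j=0}^e{\mathbf f}_jt^j$ such that
\begin{enumerate}
\item ${\mathbf f}_0={\mathbf x}$ and ${\mathbf f}_e={\mathbf y}$,
\item ${\mathbf f}_1\in L_x$ if $x$ is singular, and ${\mathbf f}_{e-1}\in L_y$
if $y$ is singular.
\end{enumerate}
Then ${\mathbf f}\mapsto{\mathbf F}({\mathbf f})$ is a morphism of affine
spaces
$$
\Phi:{\mathbf A}\to H^0\bigl(\p^1_{\o_K},\o(de)(-T-T_0)\bigr),
$$
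and $f$ is a $k$-point of $\Phi^{-1}(0)$.

We claim that the differential $u\mapsto\langle\nabla F(f),u\rangle$ of $\Phi$
at $f$ is surjective. By (\ref{main.thm}.2), it maps $\Pi H_{e'}^{n+1}$ onto
the space of forms vanishing on $D+T_0$. If $x$ is smooth, choose
$w\in k^{n+1}$ with $\langle\nabla F(f_0),w\rangle\neq 0$. If $x$ is singular,
choose $w\in\bar L_x$ with $\beta_x(f_1,w)\neq 0$. For $1\leq j\leq s-1$, the
image of $u=t^jw$ vanishes at $0$ to order exactly $j$ in the first case, and
exactly $j+1$ in the second. At $\infty$ it vanishes to order at least
$e-j>s$. These images, and the analogous ones for $y$, span the target modulo
the forms vanishing on $D+T_0$. This proves the claim.

Thus $\Phi$ is smooth at $f$, and by Hensel's lemma $f$ lifts to an
$\o_K$-point ${\mathbf f}$ of $\Phi^{-1}(0)$. It defines a morphism
$\p^1_K\to X$ sending $0$ to ${\mathbf x}$ and $\infty$ to ${\mathbf y}$.

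If $x=y$, run the same argument with $m=1$, omitting all conditions at
$\infty$. We get a curve ${\mathbf f}$ through ${\mathbf x}$ whose reduction is
an embedding. The point ${\mathbf f}(\infty)$ is R-equivalent to ${\mathbf x}$
and its reduction differs from $y$. By the first case it is also R-equivalent
to ${\mathbf y}$.

The statement about Haar measure follows from (\ref{finite.thm}), since the
forms with zero discriminant have measure zero.\qed
\end{say}

\begin{say}[Proof of (\ref{global.cor})]
Put $\theta=n\sqrt d/50$ and $N=\dim V$. Singular hypersurfaces have density
zero. By (\ref{local.thm}), it is enough to bound the upper density of the
forms whose reduction modulo some prime is not good.

The numbers $R,M,e$ do not depend on $q$. So the set of forms which are not
good is defined, over all finite fields, by a single formula in the language of
rings. By (\ref{finite.thm}) it has at most $q^{N-\theta}$ points over $\f_q$.
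By \cite{CDM}, a nonempty set defined by a fixed formula has
$\mu q^c+O(q^{c-1/2})$ points for one of finitely many pairs $(\mu,c)$ with
$\mu>0$. Over a pseudofinite field, the corresponding $c$ bounds the
transcendence degree of the points of the set. Thus, over any nonprincipal
ultraproduct of the fields $\f_p$, a form which is not good lies on a
subvariety of ${\mathbb A}^N_{\q}$ of codimension at least $2$. By compactness,
there is one closed subset $Z\subset{\mathbb A}^N_{\q}$ of codimension at least
$2$ whose reduction contains all such forms over $\f_p$, for all large $p$.

By Ekedahl's sieve \cite{Ek}, the upper density of the integral points which
reduce into $Z$ modulo some prime $p>P$ tends to $0$ as $P\to\infty$. The
primes $p\leq P$ contribute at most $\sum_pp^{-\theta}\leq 2^{1-\theta}$.\qed
\end{say}

\begin{thebibliography}{CDM}

\bibitem[BLS]{BLS} T.~Browning, P.~Le Boudec and W.~Sawin, \emph{The Hasse
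principle for random Fano hypersurfaces}, Ann. of Math. \textbf{197} (2023),
1115--1203.

\bibitem[BV]{BV} T.~Browning and P.~Vishe, \emph{Rational curves on smooth
hypersurfaces of low degree}, Algebra Number Theory \textbf{11} (2017),
1657--1675.

\bibitem[Bu]{Bu} B.~Bukh, \emph{Random algebraic construction of extremal
graphs}, Bull. London Math. Soc. \textbf{47} (2015), 939--945.

\bibitem[CDM]{CDM} Z.~Chatzidakis, L.~van den Dries and A.~Macintyre,
\emph{Definable sets over finite fields}, J. Reine Angew. Math. \textbf{427}
(1992), 107--135.

\bibitem[CZ]{CZ} Q.~Chen and Y.~Zhu, \emph{Very free curves on Fano complete
intersections}, Algebr. Geom. \textbf{1} (2014), 558--572.

\bibitem[Ek]{Ek} T.~Ekedahl, \emph{An infinite version of the Chinese remainder
theorem}, Comment. Math. Univ. St. Paul. \textbf{40} (1991), 53--59.

\bibitem[IK]{IK} A.~Iarrobino and V.~Kanev, \emph{Power sums, Gorenstein
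algebras, and determinantal loci}, Lecture Notes in Math. 1721, Springer, 1999.

\bibitem[Ka]{Ka} S.~Katz, \emph{On the finiteness of rational curves on quintic
threefolds}, Compositio Math. \textbf{60} (1986), 151--162.

\bibitem[Ko99]{Ko99} J.~Koll\'ar, \emph{Rationally connected varieties over
local fields}, Ann. of Math. \textbf{150} (1999), 357--367.

\bibitem[Ko04]{Ko04} J.~Koll\'ar, \emph{Specialization of zero cycles}, Publ.
Res. Inst. Math. Sci. \textbf{40} (2004), 689--708.

\bibitem[Ko08]{Ko08} J.~Koll\'ar, \emph{Looking for rational curves on cubic
hypersurfaces}, in: Higher-dimensional geometry over finite fields, IOS Press,
2008, 92--122.

\bibitem[KS]{KS} J.~Koll\'ar and E.~Szab\'o, \emph{Rationally connected
varieties over finite fields}, Duke Math. J. \textbf{120} (2003), 251--267.
Statements are numbered as in the arXiv version.

\bibitem[La]{La} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I},
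Springer, 2004.

\bibitem[Po]{Po} B.~Poonen, \emph{Bertini theorems over finite fields}, Ann. of
Math. \textbf{160} (2004), 1099--1127.

\bibitem[SD]{SD} H.~P.~F.~Swinnerton-Dyer, \emph{Universal equivalence for
cubic surfaces over finite and local fields}, Symposia Math. XXIV, Academic
Press, 1981, 111--143.

\bibitem[TX]{TX} Z.~Tian and Z.~Xu, \emph{Integral Tate conjecture for
one-cycles and local-global principle for rationally connected varieties},
arXiv:2612.03876.

\bibitem[Wa]{Wa} E.~Warning, \emph{Bemerkung zur vorstehenden Arbeit von Herrn
Chevalley}, Abh. Math. Sem. Univ. Hamburg \textbf{11} (1935), 76--83.

\end{thebibliography}

\end{document}
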